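\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\bbr{{\mathbf{R}}}
\def\bE{{\mathbf{E}}}
\def\bD{{\mathbf{D}}}
\def\bF{{\mathbf{F}}}
\def\bU{{\mathbf{U}}}
\def\cH{{\cal H}}
\def\cL{{\cal L}}
\def\Id{{\rm Id}}
\def\Ker{{\rm Ker}}
\def\Tr{\mathop{\rm Tr}}
\def\Opt{{\rm Opt}}
\def\low{\mathop{\rm low}}
\newcommand{\epr}{\hfill$\blacksquare$\par\medskip}
\begin{document}
\title{On the limits of verifiable nullspace conditions for sparse, block-sparse and low-rank recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Gaussian sensing map recovers all sparse or low-rank signals from few observations, but the known efficient ways to \emph{verify} that it does so need many more. We prove that this gap persists in the sum-of-squares hierarchy of semidefinite relaxations, and we find its size. We treat signals made of $K$ blocks of size $p\times q$ and of total rank at most $s$, which covers (a) $\ell_1$ recovery, (b) block-$\ell_1$ recovery, and (c) nuclear norm recovery. Up to logarithmic factors, the hierarchy needs $M=pq\min[K,s^2]$ observations to verify the nullspace property. Above this threshold its third level succeeds. With $M^{1-\epsilon}$ observations, all levels up to $M^{c\epsilon}/\ln M$ return essentially the trivial bound. In particular, no fixed level passes the square-root barrier in case (a) by more than logarithmic factors, and in case (c) no fixed level verifies recovery even of rank one matrices from fewer than $pq/\ln^{O(1)}(pq)$ observations.
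\end{abstract}

\section{Introduction}
Suppose that an unknown signal $x$ from a Euclidean space $E$ is observed through a linear {\sl sensing map} $A:E\to\bbr^m$ and is recovered by norm minimization:
\begin{equation}\label{recovery}
y=Ax\ \mapsto\ \widehat{x}(y)\in\mathop{\rm Argmin}_{u\in E}\left\{\|u\|:Au=y\right\}.
\end{equation}
The map is called {\sl $s$-good} if this reproduces every $s$-sparse signal. Goodness is equivalent to a nullspace property which is NP-hard to check \cite{TP}, so one looks for efficiently verifiable sufficient conditions. Juditsky, K{\i}l{\i}n\c{c} Karzan and Nemirovski \cite{JKN} give such conditions for usual sparsity, block sparsity and low rank in a single framework. These conditions fall far short of the truth. For usual sparsity they stop at $s=O(\sqrt{m})$ \cite{JN}, as does the semidefinite relaxation of \cite{AEG}, while a Gaussian map is good for $s$ nearly as large as $m$. For low rank, the basic condition of \cite{JKN} stops at $s=O(1)$, and the performance of an improved one is left open there.

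The question behind these results is whether better relaxations can close the gap. We answer it for Gaussian maps and the sum-of-squares (SoS) hierarchy of Lasserre and Parrilo \cite{Las,Par}. Up to logarithmic factors, the number of observations needed to verify $s$-goodness at any fixed level of the hierarchy, starting from the third, is
\begin{itemize}
\item $\min[n,s^2]$ for $s$-sparse vectors in $\bbr^n$, where goodness itself needs about $s$;
\item $p\min[K,s^2]$ for $s$ nonzero blocks among $K$ blocks of length $p$, where goodness needs about $sp$;
\item $pq$ for $p\times q$ matrices of any rank $s\geq1$, where goodness needs about $s(p+q)$.
\end{itemize}
To save a polynomial factor in any of these bounds, one needs a polynomially large level.

Earlier evidence for such a barrier is of three kinds. Wang, Berthet and Plan \cite{WBP} deduce from a planted subgraph hypothesis that the Restricted Isometry Property (RIP) is hard to certify for $s\gg\sqrt{m}$. Since RIP is only sufficient for goodness, this leaves the nullspace property open. Ding, Kunisky, Wein and Bandeira \cite{DKWB} show that low-degree polynomials do not detect a sparse vector planted in the kernel; this yields hardness of certification under the low-degree conjecture. Hsieh and Kothari \cite{HK} study refutation of random quadratic equations, a close relative of our rank one case. They prove a low-degree lower bound, and an SoS lower bound at degree four.

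SoS lower bounds of growing degree are known for planted clique \cite{BHKKMP}, tensor and sparse PCA \cite{HKPRSS,PR}, Boolean vectors in random subspaces \cite{GJJPR}, and non-Gaussian component analysis \cite{DKPP}. To the best of our knowledge, they were not known for the nullspace property at the above thresholds. Like those papers, we use the pseudo-calibration of \cite{BHKKMP}, in our case with a planted model of the type used in \cite{DKWB}. Our proof of positivity is different and involves no graph matrices.

\section{Problem description and verification routines}
\subsection{Situation}\label{situation}
Let $E=(\bbr^{p\times q})^K$ with $p\geq q$, and let $n=Kpq$. We treat $x=(x_1,...,x_K)\in E$ as a block-diagonal matrix. We write $\|x\|$ for its nuclear norm, $|x|$ for its Frobenius norm, and $\Sigma_s(x)$ for the sum of its $s$ largest singular values. For a positive integer $s$, a signal is {\sl $s$-sparse} if its rank is at most $s$. It is well known (see, e.g., \cite{JN,SPH,OH}) that $A$ is $s$-good if and only if
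\[
\gamma_s(A):=\max_x\left\{\Sigma_s(x):Ax=0,\ \|x\|\leq1\right\}<1/2.
\]
Trivially, $\gamma_s(A)\leq1$. We call $A$ {\sl Gaussian} if its $m\times n$ matrix has independent standard normal entries.

\paragraph{The hierarchy}
The quantity $\Sigma_s(x)$ is the maximum of $\langle g,x\rangle$ over partial isometries $g\in E$ of rank at most $s$. The unit ball of $\|\cdot\|$ consists of the products $ab^T$ with $|a|^2+|b|^2=2$, where $a$ and $b$ are block-diagonal with blocks of sizes $p\times(q+1)$ and $q\times(q+1)$. Thus $\gamma_s(A)$ is the maximum of $\langle g,ab^T\rangle$ over the solutions $(g,a,b,\xi)$, $\xi\in\bbr$, of the system
\begin{equation}\label{system}
A(ab^T)=0,\qquad |a|^2+|b|^2=2,\qquad gg^Tg=g,\qquad |g|^2+\xi^2=s.
\end{equation}
\begin{quote}
{\sl A {\em pseudo-expectation of level $k\geq2$} for a system of polynomial equations is a linear functional $\cL$ on polynomials of degree at most $2k$ such that $\cL[1]=1$, $\cL[f^2]\geq0$ when $\deg f\leq k$, and $\cL[ef]=0$ when $e=0$ is an equation of the system and $\deg(ef)\leq2k$.}
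\end{quote}
The $k$-th level of the SoS hierarchy is the bound
\[
\gamma_s^k(A)=\sup\left\{\cL[\langle g,ab^T\rangle]:\cL\hbox{ is a pseudo-expectation of level $k$ for (\ref{system})}\right\}\geq\gamma_s(A).
\]
This is the value of a semidefinite program of size $n^{O(k)}$. So for fixed $k$ the inequality $\gamma_s^k(A)<1/2$ is a verifiable sufficient condition for $s$-goodness.

One may also try to verify goodness through RIP or restricted eigenvalues. This requires a lower bound on $|Ag|^2$ for sparse $g$. We denote by $\rho_s^k(A)$ the infimum of $\cL[|Ag|^2]$ over pseudo-expectations of level $k$ for the last two equations of (\ref{system}) with $\cL[|g|^2]\geq1$. When $A/\sqrt{m}$ satisfies RIP of order $s$, the corresponding true minimum is of order $m$.

\subsection{Examples}
\paragraph{Example I.a: $\ell_1$ recovery} Here $p=q=1$ and $K=n$. Rank is the number of nonzero entries, and $\|\cdot\|=\|\cdot\|_1$.
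\paragraph{Example I.b: Block-$\ell_1$ recovery} Here $q=1$. Rank is the number of nonzero blocks, and $\|x\|=\sum_\ell|x_\ell|$.
\paragraph{Example II: Nuclear norm recovery} Here $K=1$, and (\ref{recovery}) is the usual recovery of a low-rank $p\times q$ matrix.

\section{Main results}
\subsection{A verifiable condition of level three}
We begin with what can be verified. Let $W:E\to E$ be linear, and let $W^{j\ell}_{(i,c),(i',c')}$ be the coefficient with which $(x_\ell)_{i'c'}$ enters $((Wx)_j)_{ic}$. Let $\Gamma^{j\ell}$ be the $pq\times pq$ matrix which has this number in row $(i,c')$ and column $(i',c)$. We denote by $\mu(W)$ the largest spectral norm of the matrices $\Gamma^{j\ell}$, $1\leq j,\ell\leq K$.
\begin{lemma}\label{easy}
For all linear maps $A,H:E\to\bbr^m$ one has $\gamma_s^3(A)\leq s\mu(\Id-H^*A)$.
\end{lemma}
{\bf Proof.} Put $W=\Id-H^*A$ and $\pi=g^Tg$, and let $\cL$ be of level 3. By (\ref{system}), $\cL[\langle g,ab^T\rangle]=\cL[\langle g\pi,W(ab^T)\rangle]$. The pair $(j,\ell)$ contributes to the last inner product the quantity
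\[
\sum_{r,t}\ \sum_{i,c',i',c}(g_j)_{ir}(b_\ell)_{c't}\ \Gamma^{j\ell}_{(i,c'),(i',c)}\ (a_\ell)_{i't}(\pi_j)_{rc}.
\]
Subtracting it from ${1\over2}\mu(W)[|g_j|^2|b_\ell|^2+|\pi_j|^2|a_\ell|^2]$ leaves a sum of squares of polynomials of degree at most 3. Sum over $j,\ell$. As $|\pi|^2=\langle g,gg^Tg\rangle$, equations (\ref{system}) give
\[
\cL[\langle g,ab^T\rangle]\leq\tfrac12\mu(W)\cL[|g|^2(|a|^2+|b|^2)]\leq s\mu(W).
\]
\epr

\subsection{The verification threshold}
Our main result says that for Gaussian maps, higher levels do little better than this simple condition.
\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. In the situation of section \ref{situation}, let $A$ be Gaussian, and let
\[
M:=pq\min[K,s^2]\geq3.
\]
{\rm (i)} If $k\geq2$ and
\begin{equation}\label{hyp}
1\leq m\leq{M\over(k\ln M)^C},
\end{equation}
then with probability at least $1-1/M$,
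\[
\gamma_s^k(A)\geq1-1/M\qquad\hbox{and}\qquad\rho_s^k(A)\leq M^{-k}.
\]
{\rm (ii)} If $m\geq\min[n,CM\ln^2n]$, then $\gamma_s^3(A)\leq1/4$ with probability at least $0.9$.
\end{theorem}
The proof is given in the appendix.

\paragraph{Comment:} The pseudo-expectation behind the bound on $\gamma_s^k(A)$ satisfies (\ref{system}) exactly. It therefore excludes all SoS proofs of degree $2k$ of the nullspace property from (\ref{system}), whatever the size of their coefficients.

Part (i) is proved in three steps. We first express the constraint $Az=0$ on a random sparse signal $z$ through a Lagrange multiplier $y\in\bbr^m$ with an imaginary coupling constant. We reveal $A$ as the endpoint of a Brownian motion, as in Eldan's stochastic localization \cite{Eld}, and follow a Cholesky factor of the joint moment matrix of $(y,z)$. Because multiplication operators commute, the resulting martingale estimates close up (section \ref{sfactor}).

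The imaginary coupling makes the joint moment matrix indefinite. The second step shows that it is nevertheless nonnegative, up to a negligible error, on functions of $z$ alone (section \ref{spositive}). There is no margin here, since the form must nearly vanish on all multiples of the entries of $Az$. The model for this step is the Gupta--Bleuler removal of states of negative norm in electrodynamics \cite{Gup}. Finally, a change of variables makes the constraints exact (section \ref{sfinal}).

\section{Application examples}
In this section $A$ is Gaussian, and statements about it hold with high probability.

\subsection{Example I.a: $\ell_1$ recovery}
The map is $s$-good once $m\geq O(1)s\ln(en/s)$ \cite{CT}. By Theorem \ref{main}, level $k$ does not verify this when $m\leq M/(k\ln M)^C$, $M=\min[n,s^2]$. In particular, for fixed $\epsilon>0$, $s\geq m^{1/2+\epsilon}$ and $n\geq m^{1+2\epsilon}$, the required level is at least a positive power of $m$.

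The linear programming condition of \cite{JN} asks for $H$ such that all columns $W_j$ of $W=\Id-H^*A$ satisfy $\Sigma_s(W_j)\leq\gamma<1/2$. It implies $\gamma_s^3(A)\leq\gamma$.
\begin{quote}{\small
To see this, put $x=ab^T$ and $t_j=(|a_j|^2+|b_j|^2)/2$. The polynomials $t_j\pm x_j$ are sums of squares. By linear programming duality, $\gamma\pm\langle g,W_j\rangle$ is a nonnegative combination of $1$, $g_i^2\pm g_i$, $1-g_i^2$ and $s-|g|^2$. Modulo (\ref{system}), each of these is the square of a polynomial of degree at most 2, and
\[
2(\gamma-\langle g,x\rangle)=\sum_j\big[(t_j+x_j)(\gamma-\langle g,W_j\rangle)+(t_j-x_j)(\gamma+\langle g,W_j\rangle)\big].
\]}
\end{quote}
Thus for Gaussian maps the square-root limit found in \cite{JN} for one linear program holds, up to logarithmic factors, at all fixed levels of the hierarchy.

\subsection{Example I.b: Block-$\ell_1$ recovery}
Here $m\geq O(1)s(p+\ln K)$ observations suffice for $s$-goodness, while $M=p\min[K,s^2]$. When $n/m$ exceeds a suitable power of $\ln n$, the largest sparsity verified at a fixed level $k\geq3$ is therefore $\sqrt{m/p}$ up to logarithmic factors. This is the order of the limit obtained in \cite{JKNP} for the particular condition proposed there.

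\subsection{Example II: Nuclear norm recovery}
The map is $s$-good once $m\geq O(1)s(p+q)$ \cite{CP}. Now $M=pq$ for every $s$, so level $k$ fails already for $s=1$ unless $m>pq/(k\ln(pq))^C$. For instance, when $p=q$ and $m=p^{2-\epsilon}$ with $0<\epsilon<1$, the map recovers all matrices of rank up to order $p^{1-\epsilon}$. Yet verifying recovery of rank one matrices requires a level at least $p^{\epsilon/C}/(2\ln p)$.

This applies to the improved condition $\Opt^*[\Id-H^*A]<1$ of \cite[Proposition 4.5]{JKN}, since $\Opt^*[\Id-H^*A]\geq2\gamma_s^3(A)$ for every $H$.
\begin{quote}{\small
In the notation of \cite{JKN}, it suffices to check that $\cL[g^T\otimes x]\in{\mathbf{Z}}_s^*\subset{\mathbf{Z}}_{2s}^*$ for $x=ab^T$ and $\cL$ of level 3. Modulo (\ref{system}),
\[
g^T\otimes x=(g^T\otimes a)(gg^T\otimes b)^T,\qquad g\otimes x=(g\otimes a)(g^Tg\otimes b)^T,
\]
and $gg^T$, $g^Tg$ are projectors of trace $|g|^2$. By the Cauchy--Schwarz inequality for $\cL$, the matrices $\cL[g^T\otimes x]$ and $\cL[g\otimes x]$ have nuclear norm at most $s$ and spectral norm at most 1. Likewise, the nuclear norm of $\cL[{\rm vec}(g^T){\rm vec}(x)^T]$ is at most $(\cL[|g|^2]\cL[|x|^2])^{1/2}\leq\sqrt{s}$. These are the constraints which define ${\mathbf{Z}}_s^*$.}
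\end{quote}
Hence that condition verifies no rank at all for Gaussian maps with $m\leq pq/(3\ln(pq))^C$.

\paragraph{Discussion} Theorem \ref{main} needs no complexity assumption, but it concerns the SoS hierarchy and not all efficient algorithms. It also concerns Gaussian maps, and does not exclude specially designed maps whose goodness is easy to verify. Finally, we have not optimized $C$. For Example I.a with $n\geq s^2$, the results of \cite{DKWB} suggest that the required level is $M/m$ up to logarithmic factors; our lower bound is a fixed power of this ratio.

\appendix
\section{Proofs}
In the appendix, $\|\cdot\|$ denotes the $L_2$ norm of a function and the operator norm of an operator.

\subsection{Test signals and the key proposition}\label{stest}
Let $\nu=\sigma L\geq2$ with positive integers $\sigma$ and $L\leq\sqrt{\nu}$. Split the coordinates of $\bbr^\nu$ into $\sigma$ groups of size $L$, called {\sl sites}. A {\sl factor} is a random vector $u\in\bbr^\nu$ with exactly one nonzero entry, equal to $\pm\sqrt{L}$, at each site. The positions and signs are uniform and independent. A {\sl test signal} is a product of independent factors
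\[
z=u^1\otimes...\otimes u^d\in\bbr^N,\qquad N=\nu_1\cdots\nu_d,\qquad1\leq d\leq3.
\]
Note that $|z|^2=N$. Let $\Omega$ be the finite probability space of $(u^1,...,u^d)$. Below, $\bE$ never averages over $A$, except in section \ref{supper}. A function on $\Omega$ has {\sl degree} at most $k$ if it is a sum of functions of at most $k$ sites each.

\begin{proposition}\label{key}
There are absolute constants $C_0,h_0,c_0>0$ such that the following holds. Let $z$ be a test signal, let $h\geq\max[h_0,\ln N]$ be an integer, and let
\begin{equation}\label{range}
N/\min_j\nu_j<m\leq Nh^{-C_0}.
\end{equation}
With probability at least $1-2^{-h}$, a Gaussian $m\times N$ matrix $A$ has all singular values in $[\sqrt{N}/2,2\sqrt{N}]$, and there is a linear functional $\cL_0$ on real functions on $\Omega$ such that $\cL_0[1]=1$ and
\[
\cL_0[f^2]\geq0,\qquad|\cL_0[(Az)_if]|\leq2^{-c_0h}\|f\|\quad(1\leq i\leq m)
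\]
whenever $\deg f+1\leq c_0h/\ln N$.
\end{proposition}
The proof occupies sections \ref{stest}--\ref{sfunctional}. The claim on singular values fails with probability at most $2e^{-N/32}$ \cite{DS}. We put
\[
\eta=(m/N)^{1/4}\leq h^{-C_0/4},\qquad w=Az/\sqrt{N}.
\]
The sign $\lesssim$ denotes an inequality up to a factor $h^{O(1)}$, with an absolute exponent {\sl independent of $C_0$}. We take $C_0$ and then $h_0$ large. So a quantity which is $\lesssim\eta$ is smaller than any prescribed negative power of $h$.

\paragraph{Blocks} Let $y\in\bbr^m$ be standard Gaussian and independent of $z$. Consider the functions on $\Omega\times\bbr^m$ which are polynomial in $y$, with the inner product $\bE[ff']$. This space is the orthogonal sum of subspaces $\cH_\alpha$, $\alpha=(\alpha_0,...,\alpha_d)$. Here $\alpha_0$ is the Hermite degree in $y$, and $\alpha_j$ is the number of sites of $u^j$ involved in the Efron--Stein decomposition. Let $P_\alpha$ be the projector onto $\cH_\alpha$, and put
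\[
|\alpha|=\sum_{j=0}^d|\alpha_j|,\qquad R_\alpha=(m^{\alpha_0}\nu_1^{\alpha_1}\cdots\nu_d^{\alpha_d})^{1/4}.
\]
Then $\dim\cH_\alpha\leq(2N)^{|\alpha|}$, and there are $\lesssim1$ indices with $|\alpha|\leq h$.

We treat a finite family $F=(F_i)$ of operators as a column, so that $\|F\|^2=\sup_{\|f\|\leq1}\sum_i\|F_if\|^2$. The product $FF'$ is the family $(F_iF_j')$, and $F^T$ is the family $(F_i^T)$. Clearly $\|FF'\|\leq\|F\|\|F'\|$. Further,
\begin{equation}\label{mixed}
\begin{array}{l}
\hbox{the block matrices $(F_iF_j'^{\,T})$ and $(F_j'^{\,T}F_i)$, with row index $i$}\\
\hbox{and column index $j$, have norm at most $\|F\|\|F'\|$.}
\end{array}
\end{equation}
Indeed, each is a composition of the column $F$ and the row $(F_j'^{\,T})_j$, applied componentwise in the second case.

Let $F^{\alpha\beta}=(P_\alpha F_iP_\beta)_i$. We say that $F$ has {\sl width} $b$ if $F^{\alpha\beta}=0$ for $|\alpha-\beta|>b$. For a family with an assigned width $b$, let $[F]_+$ and $[F]_-$ be the least numbers such that
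\[
\|F^{\alpha\beta}\|\leq[F]_+{R_\alpha\over R_\beta},\qquad\|F^{\alpha\beta}\|\leq[F]_-{R_\beta\over R_\alpha}\qquad\hbox{for }|\alpha|,|\beta|\leq h-b.
\]
A product is assigned the sum of the widths of its factors. All intermediate indices in a product then lie in the ranges allowed for both factors, so that
\[
[FF']_\pm\lesssim[F]_\pm[F']_\pm.
\]
We call $F$ {\sl lower} if $F^{\alpha\beta}=0$ whenever $R_\alpha>R_\beta$; in this case $[F]_-\leq[F]_+$. The operation $\low$ keeps the blocks with $R_\alpha<R_\beta$, halves those with $R_\alpha=R_\beta$, and deletes the rest. If the operators $F_i$ are symmetric, then $\low(F)+\low(F)^T=F$, and both terms have $[\cdot]_+$ at most $[F]_+$.

We identify a function with the operator of multiplication by it. Let $\partial=(\partial/\partial y_i)_i$, so that $y_i=\partial_i+\partial_i^T$. The families $y,z,\partial$ have widths $1,3,1$, and
\begin{equation}\label{initial}
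[y]_+\lesssim m^{1/4},\qquad[z]_+\lesssim N^{1/4},\qquad[\partial]_-\lesssim m^{-1/4}.
\end{equation}
\begin{quote}{\small
Let $f\in\cH_\beta$, $|\beta|\leq h$, $\|f\|=1$. Then $\sum_i\|\partial_if\|^2=\beta_0$ and $\sum_i\|\partial_i^Tf\|^2=m+\beta_0$, which gives the claims on $y$ and $\partial$. Now let $u$ be a factor of dimension $\nu$, with entries $u_{ji}$ at site $j$. Multiplication by $u$ changes the degree by $1$, $0$ or $-1$. The first part has norm at most $|u|=\sqrt{\nu}$. Let $\bE_j$ be averaging over site $j$, and $f^j=f-\bE_jf$, so that $\sum_j\|f^j\|^2\leq h$. Since $\bE_ju_{ji}=0$, the other two parts of $u_{ji}f$ come from $u_{ji}f^j$ only. As $\sum_iu_{ji}^2=L$, the degree-preserving part has norm at most $\sqrt{hL}\leq\sqrt{h}\nu^{1/4}$. The degree-lowering part is $\bE_j[u_{ji}f^j]$, and it has norm at most $\sqrt{h}$ by Bessel's inequality. Hence $[u]_+\leq\sqrt{h}\nu^{1/4}$. It remains to multiply over the factors.}
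\end{quote}

\subsection{Factorization along a Brownian path}\label{sfactor}
Let $\varphi=(\varphi_I)=(mN)^{-1/4}y\otimes z$, and let $B(t)=(B_I(t))$ be a standard Brownian motion in $\bbr^{m\times N}$ with $B(1)=A$. In this section $\tau$ is a formal variable, and $F^{(r)}$ is the coefficient of $\tau^r$ in a power series $F$. Put
\[
\Lambda(t)=\exp\left\{\tau\langle B(t),\varphi\rangle-\tau^2t|\varphi|^2/2\right\},\qquad\hbox{so that}\qquad d\Lambda=\tau\Lambda\sum_I\varphi_IdB_I.
\]
Define an operator-valued series $U(t)$ by $U(0)=\Id$ and
\begin{equation}\label{sde}
dU=\Big(\sum_I\Psi_IdB_I+\Theta\,dt\Big)U,\quad\Psi_I=\tau\low(U\varphi_IU^{-1}),\quad\Theta=-\low\Big(\sum_I\Psi_I^T\Psi_I\Big).
\end{equation}
The coefficient of $\tau^r$ on the right involves only $U^{(j)}$ with $j<r$. So (\ref{sde}) defines the coefficients recursively, block by block, as It\^{o} integrals. The coefficients of order $r$ of $U,U^{-1},\Psi,\Theta$ are lower and have width $4r$.

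We claim that
\begin{equation}\label{chol}
U^TU=\Lambda.
\end{equation}
This holds modulo $\tau$. Suppose that it holds modulo $\tau^r$. Since $\Lambda$ commutes with $\varphi_I$, the operator $U\varphi_IU^{-1}$ is symmetric modulo $\tau^r$. Hence $\Psi_I+\Psi_I^T=\tau U\varphi_IU^{-1}$ modulo $\tau^{r+1}$. Also $\Theta+\Theta^T+\sum_I\Psi_I^T\Psi_I=0$. By It\^{o}'s formula, $d(U^TU)=\tau U^TU\sum_I\varphi_IdB_I=d\Lambda$ modulo $\tau^{r+1}$, which proves the claim.

It follows that the members of the families
\[
Y=m^{-1/4}UyU^{-1},\qquad Z=N^{-1/4}UzU^{-1}
\]
are symmetric. They commute with each other, and $\Psi=\tau\low(YZ)$. The widths of $Y^{(r)}$ and $Z^{(r)}$ are $4r+1$ and $4r+3$.

\begin{lemma}\label{growth}
There is $\kappa=h^{O(1)}$ such that with probability at least $1-4^{-h}$, for all $t\leq1$ and $r\leq h/5$,
\[
[Y^{(r)}]_+,\ [Z^{(r)}]_+,\ [U^{(r)}]_-,\ [(U^{-1})^{(r)}]_-\ \lesssim\ \kappa^r.
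\]
\end{lemma}
{\bf Proof.} We use a standard matrix martingale inequality. Let $T(t)=\int_0^t\sum_IT_IdB_I$ be a $d_1\times d_2$ matrix, with continuous adapted $T_I$. Let $\cal V$ be the event that both the column and the row formed by the $T_I$ have norm at most $v$ throughout $[0,1]$. Then
\begin{equation}\label{mart}
{\rm Prob}\Big\{{\cal V}\hbox{ and }\sup_{t\leq1}\|T(t)\|>xv\Big\}\leq(d_1+d_2)e^{-x^2/2}.
\end{equation}
\begin{quote}{\small
Let $S(t)$ be the symmetric dilation of $T(t)$, stopped when the bound $v$ first fails. For symmetric $S,S'$, the second derivative of $\Tr e^{S+\epsilon S'}$ at $\epsilon=0$ is at most $\Tr(S'^2e^S)$. By It\^{o}'s formula, $e^{-\lambda^2v^2t/2}\Tr e^{\lambda S(t)}$ is thus a nonnegative supermartingale. Apply the maximal inequality with $\lambda=x/v$.}
\end{quote}
We apply (\ref{mart}) $\lesssim1$ times, with $x=h^2$ and $d_1+d_2\leq(2N)^{h+1}$. The total probability of failure is below $4^{-h}$.

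We prove the first three bounds by induction on $r$. The case $r=0$ is (\ref{initial}). For $r\geq1$ we show that the three quantities are at most $\kappa^r$. In this induction the factors hidden in $\lesssim$ depend on neither $r$ nor $\kappa$. The bounds for orders below $r$ give, for $j\leq r$,
\begin{equation}\label{psi}
[\Psi^{(j)}]_-\leq[\Psi^{(j)}]_+\lesssim\kappa^{j-1},\qquad[(\Psi^{(j)})^T]_+\lesssim\kappa^{j-1}.
\end{equation}
For any family $F$, the row $(P_\alpha F_I^TP_\gamma)_I$ has norm
\begin{equation}\label{row}
\|F^{\gamma\alpha}\|\leq[F]_-R_\alpha/R_\gamma.
\end{equation}
Applying this to the coefficients of $\Psi$, we get $[\Theta^{(j)}]_-\leq[\Theta^{(j)}]_+\lesssim\kappa^{j-2}$.

Let $X$ be $Y$ or $Z$. It\^{o}'s formula gives
\begin{equation}\label{dX}
dX_i=\sum_IC_{iI}dB_I+\Big(\Theta X_i-X_i\Theta-\sum_IC_{iI}\Psi_I\Big)dt,\qquad C_{iI}=\Psi_IX_i-X_i\Psi_I.
\end{equation}
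Since $\Psi_I+\Psi_I^T$ commutes with $X_i$, we have a second expression for the same operator:
\begin{equation}\label{second}
C_{iI}=X_i\Psi_I^T-\Psi_I^TX_i.
\end{equation}
Consider the operators $P_\alpha C_{iI}^{(r)}P_\beta$. By (\ref{dX}) and (\ref{psi}), the column they form over all pairs $(i,I)$ has norm $\lesssim\kappa^{r-1}R_\alpha/R_\beta$. By (\ref{second}), (\ref{mixed}), (\ref{row}) and (\ref{psi}), the block matrix they form with row index $i$ and column index $I$ obeys the same bound. These are exactly the two norms needed in (\ref{mart}) for the martingale part of $(X^{(r)})^{\alpha\beta}$. So this part has norm $\lesssim\kappa^{r-1}R_\alpha/R_\beta$.

The drift term $\sum_IC_{iI}\Psi_I$ is the product of the above block matrix and the column $\Psi$. Hence the coefficient of order $r$ of the whole drift has $[\cdot]_+\lesssim\kappa^{r-2}$. We conclude that $[X^{(r)}]_+\lesssim\kappa^{r-1}$.

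Now consider (\ref{sde}). The column formed by the operators $P_\alpha(\Psi_IU)^{(r)}P_\beta$ has norm $\lesssim\kappa^{r-1}R_\beta/R_\alpha$, by the first part of (\ref{psi}). Their row obeys the same bound by the second part, because the row $(P_\alpha\Psi_I^{(j)}P_\gamma)_I$ has norm at most $[(\Psi^{(j)})^T]_+R_\gamma/R_\alpha$. With (\ref{mart}) and the bound on $\Theta$, this gives $[U^{(r)}]_-\lesssim\kappa^{r-1}$.

Taking for $\kappa$ a large enough power of $h$ closes the induction. The bound on $U^{-1}$ follows, after enlarging $\kappa$, from $(U^{-1})^{(r)}=-\sum_{j=1}^rU^{(j)}(U^{-1})^{(r-j)}$. \epr

From now on we assume the bounds of the lemma and the bounds on the singular values of $A$. We set $t=1$, and we absorb fixed powers of $\kappa$ in $\lesssim$. Since $|z|^2=N$,
\begin{equation}\label{Lambda}
\Lambda=\exp\left\{(\tau/\eta)\langle y,w\rangle-(\tau/\eta)^2|y|^2/2\right\}.
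\end{equation}
We shall take $\tau={\rm i}\eta$, where ${\rm i}^2=-1$. The motivation is that the average of (\ref{Lambda}) over $y$ then formally becomes a multiple of the delta function of $w$.

\begin{lemma}\label{deriv}
Let $D_i=U\partial_iU^{-1}$, $1\leq i\leq m$, and let $w_i^-$ be the part of $w_i$ which lowers each of $\alpha_1,...,\alpha_d$ by one. Then
\begin{eqnarray}
&&D_iD_j=D_jD_i,\qquad D_iD_j^T-D_j^TD_i=(1+\tau^2/\eta^2)\delta_{ij}\Id,\label{ccr}\\
&&D^{(0)}=\partial,\qquad D^{(1)}=-w^-/\eta,\qquad\|(D^{(r)})^{\alpha\beta}\|\lesssim\kappa^r/\eta,\label{Dbound}
\end{eqnarray}
the last bound holding for $r\leq h/5$ and $|\alpha|,|\beta|\leq h-4r-1$.
\end{lemma}
{\bf Proof.} By (\ref{chol}), $D_i^T=U\Lambda^{-1}(y_i-\partial_i)\Lambda U^{-1}$. With (\ref{Lambda}) this gives
\begin{equation}\label{ibp}
D_i+D_i^T=U\left((1+\tau^2/\eta^2)y_i-(\tau/\eta)w_i\right)U^{-1},
\end{equation}
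and (\ref{ccr}) follows.

Since $U$ and $U^{-1}$ are lower, the right side of (\ref{ibp}) has no blocks with $R_\alpha/R_\beta>N^{1/4}$. Being symmetric, it has none with $R_\beta/R_\alpha>N^{1/4}$. All nonzero blocks of $D$ have $R_\alpha<R_\beta$, so they coincide with the corresponding blocks of $D+D^T$. They thus satisfy $R_\beta/R_\alpha\leq N^{1/4}$. Lemma \ref{growth} and (\ref{initial}) give $[D^{(r)}]_-\lesssim\kappa^rm^{-1/4}$, and the bound in (\ref{Dbound}) follows.

Finally, $D_i^{(1)}=U^{(1)}\partial_i-\partial_iU^{(1)}$, where $U^{(1)}=\eta^{-1}\low\big(\sum_j(\partial_j+\partial_j^T)w_j\big)$. Split $w_j$ into parts $w_j^\varepsilon$ which shift $(\alpha_1,...,\alpha_d)$ by $\varepsilon\in\{-1,0,1\}^d$. These parts commute with $\partial$ and $\partial^T$, and $\low$ multiplies each of $\partial_jw_j^\varepsilon$, $\partial_j^Tw_j^\varepsilon$ by a constant. Only the terms $\partial_i^Tw_i^\varepsilon$ fail to commute with $\partial_i$. Such a term multiplies $R_\alpha^4$ by $m\prod_l\nu_l^{\varepsilon_l}$. By (\ref{range}), this is less than 1 for $\varepsilon=(-1,...,-1)$ and greater than 1 otherwise. Hence $D_i^{(1)}=-w_i^-/\eta$. \epr

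\subsection{Positivity on functions which do not depend on $y$}\label{spositive}
We now allow complex-valued functions. Put $r_0=\lfloor h/100\rfloor$ and
\[
\omega(\alpha)=\alpha_0+(\alpha_1+...+\alpha_d)/d,\qquad\cH=\bigoplus_{\omega(\alpha)\leq10r_0}\cH_\alpha.
\]
On $\cH$ we have $|\alpha|\leq30r_0$, so all blocks used below are in the range of Lemmas \ref{growth} and \ref{deriv}. Let $J$ and $G$ act on $\cH_\alpha$ as multiplication by $(-1)^{\alpha_0}$ and $2^{\omega(\alpha)}$. They act componentwise on $\cH^m$ and $\cH^{m\times m}$.

Let $\bD:\cH\to\cH^m$ be the compression to $\cH$ of $\sum_{r\leq r_0}({\rm i}\eta)^rD^{(r)}$, and let $\bD'$ be its complex conjugate. Since $J\varphi J=-\varphi$, (\ref{sde}) gives $JU^{(r)}J=(-1)^rU^{(r)}$. Therefore
\begin{equation}\label{parity}
\bD'=-J\bD J.
\end{equation}
Below, {\sl exponentially small} means at most $2^{-ch}$ with an absolute constant $c>0$.

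\begin{lemma}\label{noghost}
There is an exponentially small $\epsilon_0$ such that $\langle v,Jv\rangle\geq-\epsilon_0$ for all $v\in\cH$ with $\|Gv\|\leq1$ and $\|\bD v\|\leq2^{-r_0}$.
\end{lemma}
{\bf Proof.} We shall modify $v$ repeatedly, almost without changing $\langle v,Jv\rangle$, in such a way that its norm decreases as long as this form is negative.

Put $\|T\|_G=\max[\|T\|,\|GTG^{-1}\|]$. Call $T$ {\sl tame} if $\|T\|_G\lesssim1$, and {\sl negligible} if $\|TG^{-1}\|$ is exponentially small. The product of a tame and a negligible operator, in either order, is negligible. The projector onto the blocks with $\omega>r_0$ is negligible.

\medskip
{\bf 1$^0$. Approximate relations.} Let $\bD_\circ=\partial-{\rm i}w^-$ and $\bD'_\circ=\partial+{\rm i}w^-$. Both lower $\omega$ by exactly one. They are tame, because $\|A\|\leq2\sqrt{N}$ and the degree-lowering part of a factor has norm at most $\sqrt{h}$. All their components commute, since $w_i^-w_j^-$ is the part of $w_iw_j=w_jw_i$ which lowers each of $\alpha_1,...,\alpha_d$ by two. By (\ref{Dbound}),
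\[
\|\bD-\bD_\circ\|_G+\|\bD^*-\bD_\circ^*\|_G\lesssim\eta^{-1}\sum_{r\geq2}(16\eta\kappa)^r\lesssim\eta,
\]
and similarly for $\bD'$. For an operator built from $\bD,\bD'$, the subscript $\circ$ will denote the same operator built from $\bD_\circ,\bD'_\circ$.

Define $\bF:\cH^m\to\cH^{m\times m}$ by $(\bF g)_{ij}=(\bD_ig_j-\bD_jg_i)/\sqrt2$. We claim that
\begin{equation}\label{negl}
\bF\bD\quad\hbox{and the block matrix}\quad(\bD_i\bD_j'^{\,*}-\bD_j'^{\,*}\bD_i)_{ij}\quad\hbox{are negligible.}
\end{equation}
Both operators are tame, so it suffices to consider inputs with $\omega\leq r_0$. For these inputs the compression has no effect. The operator $\bD_j'^{\,*}$ is the truncation of $D_j^T$, and $1+\tau^2/\eta^2$ vanishes at $\tau={\rm i}\eta$. So by (\ref{ccr}) only products of coefficients of total order above $r_0$ remain. By (\ref{Dbound}) and (\ref{mixed}) their total norm is $\lesssim\eta^{-2}(\eta\kappa)^{r_0+1}\lesssim2^{-r_0}$.

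\medskip
{\bf 2$^0$. An approximate projector onto $\Ker\,\bD$.} Let $P$ be the projector of $\cH^m$ onto the blocks with $\omega>10r_0-1$. Consider the Hodge-type Laplacian
\[
\Delta=\bD\bD^*+\bF^*\bF+P.
\]
The operator $\Delta_\circ$ commutes with $G$. We claim that $\Delta_\circ\succeq\Id$. This is clear on the range of $P$. For $g$ with $Pg=0$ the compression has no effect, and expanding the squares gives
\[
\langle g,\Delta_\circ g\rangle=\sum_{i,j}\|(\bD_\circ)_ig_j\|^2+\|g\|^2+\sum_{i,j}\big\langle g_i,\big(w_i^-(w_j^-)^T-(w_j^-)^Tw_i^-\big)g_j\big\rangle.
\]
Compare the coefficients of $\tau^2$ in the second identity of (\ref{ccr}), and multiply by $\eta^2$. The terms involving $D^{(2)}$ then have norm $\lesssim\eta$, by (\ref{Dbound}) and (\ref{mixed}). So the block matrix in the last sum differs from the identity by $\lesssim\eta$. That sum is therefore nonnegative, and the claim follows.

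Since $\|\Delta-\Delta_\circ\|_G\lesssim\eta$, the Neumann series shows that $\Delta^{-1}$ is tame and $\|\Delta^{-1}-\Delta_\circ^{-1}\|_G\lesssim\eta$. Put
\[
\Pi=\Id-\bD^*\Delta^{-1}\bD.
\]
Then $\|\Pi-\Pi_\circ\|_G\lesssim\eta$. Also $0\preceq\Pi_\circ\preceq\Id$, because $\Delta_\circ\succeq\bD_\circ\bD_\circ^*$.

The operator $\bD\Pi$ is negligible. Indeed,
\[
\bD\Pi=S+P\Delta^{-1}\bD,\qquad S=\bF^*\bF\Delta^{-1}\bD,
\]
and the second term is negligible. By (\ref{negl}), $\bF\bD\Pi$ is negligible, hence so is $\bF S$. Finally, $S^*S=(\bF\Delta^{-1}\bD)^*\bF S$ gives $\|SG^{-1}\|^2\lesssim\|\bF SG^{-1}\|$.

\medskip
{\bf 3$^0$. Descent.} Choose $\lambda=h^{-O(1)}\leq1$ with $\lambda\|\bD'\|^2\leq1$ and $\lambda\|\bD'_\circ\|^2\leq1$. Put
\[
T=\Id-\lambda\sum_i\bD_i'^{\,*}\Pi\bD_i',\qquad v_l=T^lv,\qquad0\leq l\leq l_0:=\lceil h/\lambda\rceil.
\]
The operator $T_\circ$ is a contraction which commutes with $G$, and $\|T-T_\circ\|_G\lesssim\eta$. Hence $\|Gv_l\|\leq2$ for all $l\leq l_0$. By (\ref{negl}) and 2$^0$, the operator $\bD T-\bD$ is negligible. So all $\|\bD v_l\|$ are exponentially small.

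Write $v_{l+1}=v_l-\lambda\bD'^{\,*}g$ with $g=(\Pi\bD_i'v_l)_i$. By (\ref{parity}),
\[
\langle v_{l+1},Jv_{l+1}\rangle-\langle v_l,Jv_l\rangle=\lambda\,{\rm Re}\,\langle J\bD(v_l+v_{l+1}),g\rangle.
\]
Thus there is an exponentially small $\epsilon\geq2^{-h/2}$, independent of $v$, such that
\[
\|\bD v_l\|\leq\epsilon,\qquad|\langle v_l,Jv_l\rangle-\langle v,Jv\rangle|\leq\epsilon\qquad(l\leq l_0).
\]

Suppose that $\langle v,Jv\rangle<-2\epsilon$. Then $\langle v_l,Jv_l\rangle<-\epsilon$ for all $l\leq l_0$. In particular $\|v_l\|^2>\epsilon$, so $\|\bD v_l\|\leq\sqrt{\epsilon}\|v_l\|$. Moreover, more than half of $\|v_l\|^2$ comes from blocks with odd $\alpha_0$, so $\|\partial v_l\|^2\geq\|v_l\|^2/2$. Since $2\partial=\bD_\circ+\bD_\circ'$ differs from $\bD+\bD'$ by $\lesssim\eta$, we get
\[
\|\bD'v_l\|\geq\|v_l\|.
\]
On the other hand, the components of $\bD_\circ$ and $\bD'_\circ$ commute, whence
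\[
\|\bD'v_l-g\|\lesssim\|(\bD_j\bD_i'v_l)_{ij}\|\lesssim\|\bD v_l\|+\eta\|v_l\|.
\]
So $\|\bD'v_l-g\|\leq\|v_l\|/2$. Consequently,
\begin{eqnarray*}
\|v_{l+1}\|^2&\leq&\|v_l\|^2-2\lambda\,{\rm Re}\,\langle\bD'v_l,g\rangle+\lambda\|g\|^2\\
&=&\|v_l\|^2-\lambda\left(\|\bD'v_l\|^2-\|\bD'v_l-g\|^2\right)\ \leq\ (1-3\lambda/4)\|v_l\|^2.
\end{eqnarray*}
Then $\|v_{l_0}\|^2\leq e^{-3h/4}<\epsilon$, a contradiction. The lemma holds with $\epsilon_0=2\epsilon$. \epr

\subsection{Proof of Proposition \ref{key}}\label{sfunctional}
For a real function $f$ on $\Omega$ put
\[
\cL_1[f]=\sum_{r\leq r_0}({\rm i}\eta)^r\,\bE[\Lambda^{(r)}f].
\]
This is a real number, since the terms with odd $r$ are odd in $y$. Let $\|f\|=1$ and $\deg f\leq k\leq r_0$. By Lemma \ref{growth},
\begin{equation}\label{Uf}
\|U^{(r)}f\|\lesssim\kappa^rN^{k/4},\qquad\|U^{(r)}y_i\|\lesssim\kappa^rN^{1/4}\qquad(r\leq r_0+1),
\end{equation}
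where $y_i$ is regarded as a function. Taking $f=1$ and using (\ref{chol}), we get $|\cL_1[1]-1|\lesssim\eta$.

\paragraph{Positivity} Let $\bU=\sum_{r\leq r_0}({\rm i}\eta)^rU^{(r)}$. Then $\bU f\in\cH$ and $\|G\bU f\|\lesssim N^k$. As $f$ does not depend on $y$, we have $DUf=U\partial f=0$. So only terms of total order above $r_0$ remain in $\bD\bU f$, and $\|\bD\bU f\|\lesssim2^{-r_0}N^k$. The complex conjugate of $\bU f$ is $J\bU f$, because $Jf=f$. Therefore (\ref{chol}) and (\ref{Uf}) give
\[
\left|\cL_1[f^2]-\langle\bU f,J\bU f\rangle\right|\lesssim2^{-r_0}N^k.
\]
Apply Lemma \ref{noghost} to $\bU f/(h^{O(1)}N^k)$. We obtain
\begin{equation}\label{almostpos}
\cL_1[f^2]\geq-\epsilon_1N^{2k}
\end{equation}
with an exponentially small $\epsilon_1$ which does not depend on $k$ or $f$.

\paragraph{The constraints} Gaussian integration by parts in $y_i$ and (\ref{Lambda}) yield the identity of formal series
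\[
(\tau/\eta)\bE[\Lambda w_if]=(1+\tau^2/\eta^2)\bE[\Lambda y_if].
\]
Put $e_r=\bE[\Lambda^{(r)}y_if]$. By (\ref{chol}) and (\ref{Uf}), $|e_r|\lesssim\kappa^rN^{k+1}$ for $r\leq r_0+1$. Truncate the identity at order $r_0+1$ and set $\tau={\rm i}\eta$. The right side telescopes, and
\begin{equation}\label{almostzero}
|\cL_1[w_if]|=\left|({\rm i}\eta)^{r_0}e_{r_0}+({\rm i}\eta)^{r_0+1}e_{r_0+1}\right|\lesssim2^{-r_0}N^{k+1}.
\end{equation}

Now set
\[
\cL_0={\cL_1+\sqrt{\epsilon_1}\,\bE\over\cL_1[1]+\sqrt{\epsilon_1}}.
\]
Let $k+1\leq c_0h/\ln N$, so that $N^{k+1}\leq e^{c_0h}$. For small enough $c_0$ we have $k\leq r_0$, and (\ref{almostpos}) gives $\cL_0[f^2]\geq0$. The required bound on $\cL_0[(Az)_if]$ follows from (\ref{almostzero}) and $|\bE[w_if]|\leq2\sqrt{N}$, after decreasing $c_0$ if necessary. \epr

\subsection{Proof of Theorem \ref{main}(i)}\label{sfinal}
{\bf 1$^0$. Choice of the test signal.} Let $h=\lceil C_1k\ln M\rceil$ with a large absolute constant $C_1$. Put $Q=h^{C_0}$ and $\sigma=\lfloor\sqrt{\min[K,s^2]}\rfloor$. As $k\ln M>2$, for large $C$ condition (\ref{hyp}) implies $m\leq M/(4Q)^4$.

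Consider three independent factors: one of dimension $\sigma^2$ with $\sigma$ sites, one of dimension $p$ with $p$ sites, and one of dimension $q$ with $q$ sites. Keep those of dimension at least $4Q$, and replace each of the others by the first basis vector. The product $N$ of the dimensions kept satisfies
\[
M\geq N\geq{M\over4(4Q)^3}\geq mQ.
\]
So at least one factor is kept, and the factors kept form a test signal $z\in\bbr^N$. The number $m'=\lfloor N/Q\rfloor$ is at least $m$ and at least $N/(2Q)$, so it satisfies (\ref{range}).

Rescale the three vectors, padding the first with zeros, to get $\chi\in\{0,\pm1\}^K$ and unit vectors $u\in\bbr^p$, $v\in\bbr^q$. The number $s'=|\chi|^2\in\{1,\sigma\}$ is nonrandom and at most $s$. Put
\[
g=(\chi_\ell uv^T)_{\ell\leq K},\qquad\xi=\sqrt{s-s'}.
\]
These satisfy the last two equations of (\ref{system}). The signal $g$ lies in a fixed coordinate subspace $E'\subset E$ of dimension $N$, in which $g=\sqrt{s'/N}\,z$. Restrict $A$ to $E'$ and append $m'-m$ independent Gaussian rows to obtain $A'$. With probability at least $1-2^{-h}\geq1-1/M$, Proposition \ref{key} provides a functional $\cL_0$ for $A'$. For large $C_1$ its conclusions hold for all functions of degree at most $12k$.

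The entries of $g$ have degree at most 3. So $f\mapsto\cL_0[f(g,\xi)]$ is admissible in the definition of $\rho_s^k(A)$, and
\[
\rho_s^k(A)\leq{s'\over N}\sum_{i\leq m}\cL_0[(A'z)_i^2]\leq2^{-c_0h}M^{O(1)}\leq M^{-k}.
\]

\medskip
{\bf 2$^0$. Making the constraints exact.} Let
\[
e=-A'^T(A'A'^T)^{-1}A'g/s'\in E',
\]
so that $g/s'+e\in\Ker(A)$ and $|e|\leq1$. Let $I_\ell$ be the diagonal $q\times q$ zero-one matrix which marks the columns of block $\ell$ used by $E'$. Then $\sum_\ell|I_\ell|^2\leq N$ and $e_\ell I_\ell=e_\ell$. Put
\[
a_\ell=\big[\chi_\ell u/\sqrt{s'},\ Me_\ell\big],\qquad b_\ell=\big[\chi_\ell^2v/\sqrt{s'},\ I_\ell/M\big].
\]
Then $ab^T=g/s'+e$, and
\[
\theta:={|a|^2+|b|^2\over2}=\theta_0+{M^2|e|^2\over2}
\]
with a constant $\theta_0\in[1,1+1/(2M)]$. At every point of $\Omega$, the two collections
\[
\zeta_\pm=(g,\pm a/\sqrt{\theta},\pm b/\sqrt{\theta},\xi)
\]
solve the whole system (\ref{system}). For a polynomial $f$ of degree at most $2k$ define
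\[
\cL'[f]=\cL_0\left[\theta^{2k}\,{f(\zeta_+)+f(\zeta_-)\over2}\right].
\]
This functional vanishes on all multiples of the equations (\ref{system}).

Let $\deg f\leq k$, and let $f_0,f_1$ be the even and odd parts of $f$ with respect to $(a,b)$. Then
\[
\cL'[f^2]=\cL_0\left[\big(\theta^kf_0(\zeta_+)\big)^2+\theta\big(\theta^{k-1/2}f_1(\zeta_+)\big)^2\right].
\]
The entries of $g,a,b$ have degree at most 3, and $\theta$ is a sum of squares of functions of degree at most 3. The two squared expressions involve only nonnegative integer powers of $\theta$ and have degree at most $9k$. So the argument of $\cL_0$ is a sum of squares of functions of degree at most $9k+3\leq12k$, and $\cL'[f^2]\geq0$.

\medskip
{\bf 3$^0$. The value.} Since $\langle g,g/s'\rangle=1$, we can write
\[
\theta^{2k}=\theta_0^{2k}+\langle e,f'\rangle,\qquad\theta^{2k-1}\langle g,g/s'+e\rangle=\theta_0^{2k-1}+\langle e,f''\rangle.
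\]
Here $f',f''$ are $E'$-valued functions of degree at most $12k$, bounded by $M^{O(k)}$. The vector $e$ is the image of $A'z$ under a matrix of norm at most 1. By Proposition \ref{key}, the values of $\cL_0$ on $\langle e,f'\rangle$ and $\langle e,f''\rangle$ have magnitude at most $2^{-c_0h}M^{O(k)}$. For large $C_1$ this is at most $\epsilon:=1/(10M)$. Thus $\cL'[1]>0$, the functional $\cL'/\cL'[1]$ is a pseudo-expectation of level $k$ for (\ref{system}), and
\[
\gamma_s^k(A)\geq{\theta_0^{2k-1}-\epsilon\over\theta_0^{2k}+\epsilon}\geq{1-2\epsilon\over\theta_0}\geq1-{1\over M}.
\]
\epr

\subsection{Proof of Theorem \ref{main}(ii)}\label{supper}
If $m\geq n$, then almost surely $H^*A=\Id$ for some $H$, and Lemma \ref{easy} applies. So let $CM\ln^2n\leq m<n$; then $M=pqs^2$. Take $H=A/m$ and $W=\Id-H^*A$. Let $A_i^\ell\in\bbr^{p\times q}$ be block $\ell$ of row $i$ of $A$. Up to a permutation of columns,
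\[
\Gamma^{j\ell}=-{1\over m}\sum_{i=1}^m\big(X_i^{j\ell}-\bE X_i^{j\ell}\big),\qquad X_i^{j\ell}=A_i^j\otimes(A_i^\ell)^T,
\]
where $\bE$ now averages over $A$. Let $X_i$ be the direct sum of the $X_i^{j\ell}$ over $j,\ell$; its size is at most $n^2$. Symmetrization and the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tro} give
\[
\bE\mu(W)\leq O(1){\sqrt{\ln n}\over m}\ \bE\max\Big[\Big\|\sum_iX_iX_i^T\Big\|,\Big\|\sum_iX_i^TX_i\Big\|\Big]^{1/2}.
\]
Both norms under the maximum are at most
\[
\max_{i,\ell}\|A_i^\ell\|^2\ \cdot\ \max_j\|[A_1^j,...,A_m^j]\|^2.
\]
A Gaussian $d_1\times d_2$ matrix has norm above $\sqrt{d_1}+\sqrt{d_2}+t$ with probability at most $e^{-t^2/2}$ \cite{DS}. So the two factors have expectations $O(p+\ln n)$ and $O(p+mq+\ln n)=O(mq)$. By the Cauchy--Schwarz inequality,
\[
s\,\bE\mu(W)\leq O(1)\,s\sqrt{pq/m}\,\ln n\leq O(1)/\sqrt{C}.
\]
For large $C$, Markov's inequality and Lemma \ref{easy} complete the proof. \epr

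\end{document}
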